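\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand\norm[1]{\left\| #1 \right\|}
\newcommand\ip[2]{\left\langle #1, #2 \right\rangle}
\newcommand\Z{\mathbb{Z}}
\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\T{\mathbb{T}}
\newcommand\cN{\mathcal{N}}
\newcommand\cE{\mathcal{E}}
\newcommand\cB{\mathcal{B}}
\newcommand\cP{\mathcal{P}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\IM}{Im}
\DeclareMathOperator{\Ran}{Ran}

\newtheorem{mythm}{Theorem}[section]
\newtheorem{mylemma}{Lemma}[section]
\newtheorem{mycor}{Corollary}[section]
\newtheorem{mydef}{Definition}[section]
\newtheorem{myq}{Question}
\theoremstyle{remark}
\newtheorem{Remark}{Remark}
\numberwithin{equation}{section}

\title{The log-star law for spectral measures in the localized regime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
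Singular continuous spectrum appears inside the regime of Anderson localization at exceptional phases and couplings. We find the scale on which it lives. Let $\log^*x$ be the number of logarithms needed to bring $x$ down to $1$. For an analytic one-frequency Schr\"odinger operator with Diophantine frequency, we prove that at every phase the spectral measure on energies with positive Lyapunov exponent and acceleration at most $\kappa$ is carried by a set of $\sigma$-finite Hausdorff measure for the gauge $(2\kappa)^{-\log^*(1/t)}$. The supercritical almost Mathieu operator attains this gauge. For rank one perturbations of the localized Anderson model, in any dimension, we prove that the optimal gauge is $1/\log^*(1/t)$. Earlier bounds were logarithmic. We also show that, at every phase, quasiperiodic wave packets stay for all time on a set with $O((2\kappa)^{2\log^*R})$ sites in each interval of length $R$, up to arbitrarily small mass.
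\end{abstract}

\maketitle

\section{Introduction}

Anderson localization is a statement about almost every value of a parameter, and it can fail at the remaining values. Two instances of this have been known since 1994:
\begin{enumerate}
\item A quasiperiodic operator with an even potential has no eigenvalues for a generic phase \cite{JS}. Yet it is localized for typical frequency and phase when the potential is analytic and the Lyapunov exponent is positive \cite{BG,J}.
\item A generic change of the potential at one site destroys the dense point spectrum of the Anderson model \cite{DMS,Go2}.
\end{enumerate}
In both cases the spectral measures become singular continuous. This paper determines how far from pure point they can get.

In 1996, del Rio, Jitomirskaya, Last and Simon \cite{DJLS} showed that the measures in (2) have Hausdorff dimension zero for every coupling. In 1999 and 2000, Jitomirskaya and Last \cite{JL1,JL2} reached the same conclusion for half-line operators with positive upper Lyapunov exponent, and for the supercritical almost Mathieu operator at every phase. In 2007, Simon \cite{Si2} showed that, in an ergodic family with positive Lyapunov exponent, almost every spectral measure is carried by a set of capacity zero.

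In 2021, Landrigan and Powell \cite{LP} introduced complete families of gauge functions in order to tell zero-dimensional measures apart. On the half-line they proved that positive upper Lyapunov exponent forces singularity for the gauge $1/(\ln(1/t)(\ln\ln(1/t))^2)$, and that sparse barriers come close to this bound. For rank one perturbations of operators on $\Z^\nu$ with semi-uniformly localized eigenfunctions, they bounded the logarithmic dimension by $\nu$. Prompted by \cite{JLiu}, they also predicted that phase resonances produce measures too singular for the logarithmic dimension to describe.

We know of no bound beyond the logarithmic scale that holds for all phases in (1) or for all couplings in (2). Recent localization theorems at a fixed frequency, such as \cite{CSZ}, discard a null set of phases. Two questions therefore remain.

\begin{myq}
For which gauges are the spectral measures of an analytic quasiperiodic operator with positive Lyapunov exponent singular at every phase?
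\end{myq}

\begin{myq}
For which gauges are the spectral measures of the localized Anderson model singular after every change of the potential at the origin?
\end{myq}

Both answers lie beyond every iterated logarithm. They involve the function $\log^*$, which counts logarithms and is at most $4$ up to $10^{10^6}$.

For Question 1, we prove that the gauge $(2\kappa)^{-\log^*(1/t)}$ is an upper bound for every analytic potential, every Diophantine frequency and every phase, where $\kappa$ bounds Avila's acceleration (Theorem \ref{UPPER}). For every even potential, $2^{-\log^*(1/t)}$ is a lower bound on a dense set of phases (Theorem \ref{LOWER}). The two bounds meet for the almost Mathieu operator: its spectral measures are $\xi$-singular at every phase if and only if
\[\liminf_{t\to0}\ \xi(t)\,2^{\log^*(1/t)}=0.\]
For Question 2, the necessary and sufficient condition is
\[\liminf_{t\to0}\ \xi(t)\,\log^*(1/t)=0,\]
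almost surely and in every dimension (Theorem \ref{ANDERSON}). These are our main results. We also obtain a substitute for dynamical localization that is valid at every phase (Theorem \ref{DYN}), and we show that the phenomenon (1) does not require an even potential (Theorem \ref{GENERIC}).

The reason for the appearance of $\log^*$ is the following. A box of size $R$ locates the relevant energies up to an error $e^{-cR}$. If only boundedly many levels of the box fit into a window of length $R^{-C}$, then a window of length $\epsilon$ can be replaced by boundedly many windows of length $\exp(-\epsilon^{-c})$. This step can be repeated. The work lies in bounding the number of levels for \emph{all} values of the parameter, and in showing that the branching it permits really occurs.

Several ingredients come from earlier work. Our count of singular sites adapts the interpolation argument of Jitomirskaya \cite{J}, with the acceleration \cite{Av} in place of the degree. Closely related counts of zeros of determinants are due to Goldstein and Schlag \cite{GS1} and to Han and Schlag \cite{HS}. For the almost Mathieu operator, the sparseness of resonances and the hierarchy of reflected peaks appear in \cite{AJ,JLiu}. Theorem \ref{LOWER} iterates the reflection argument of \cite{JS}. In the random case we use Minami's estimate \cite{Mi}, Klopp's idea of comparing gradients of eigenvalues \cite{Kl}, and a quantitative form of Simon's cyclicity argument \cite{Si1}.

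Section \ref{sec:main} contains the definitions and statements. Section \ref{sec:count} bounds the number of approximate eigenfunctions of a quasiperiodic operator, and Sections \ref{sec:upper} and \ref{sec:lower} prove Theorems \ref{UPPER} and \ref{LOWER}. Section \ref{sec:general} gives a general method for splitting atoms by tuning one parameter. Section \ref{sec:anderson} treats the Anderson model, and Section \ref{sec:dyn} treats dynamics.

\section{Preliminaries and main results}\label{sec:main}

A \emph{gauge} is a nondecreasing function $\rho:(0,1)\to(0,\infty)$ with $\rho(0+)=0$. We write $h^\rho$ for the associated Hausdorff measure. We write $\cN(X,t)$ for the least number of closed intervals of length $t$ that cover $X$.

\begin{mydef}
Let $\mu$ be a finite Borel measure on $\R$. It is \emph{$\rho$-singular} if it is carried by an $h^\rho$-null set, and \emph{$\rho$-continuous} if it vanishes on all such sets. It is \emph{uniformly $\rho$-H\"older} if $\mu(I)\le C\rho(|I|)$ for all short intervals $I$. It is \emph{$\rho$-thin} if it is carried by a countable union of compact sets $X$, each satisfying
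\[\cN(X,t)\le C_X/\rho(t),\qquad 0<t<1.\]
\end{mydef}

Since $h^\xi(X)\le\liminf_{t\to0}\xi(t)\cN(X,t)$, a $\rho$-thin measure is carried by a set of $\sigma$-finite $h^\rho$-measure, and it is $\xi$-singular whenever $\liminf_{t\to0}\xi/\rho=0$. A uniformly $\rho$-H\"older measure is $\xi$-continuous whenever $\liminf_{t\to0}\xi/\rho>0$. So if a measure has both properties, its behavior is known for every gauge.

\begin{mydef}
Let $\exp_m$ be the $m$-fold iterate of $\exp$, and let $\log^*x$ be the least $m\ge0$ with $x\le\exp_m(1)$. For $K>1$ put
\[\rho_K(t)=K^{-\log^*(1/t)},\qquad \rho_*(t)=\frac1{\log^*(1/t)}.\]
\end{mydef}

Up to bounded factors these gauges can be made smooth and strictly increasing. Then $\{\rho_K\}_{K>1}$ and $\{\rho_*^s\}_{s>0}$ are complete families in the sense of \cite{LP}. All their members tend to zero more slowly than any negative power of any iterated logarithm of $1/t$.

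We will use the following facts about a sequence $x_j\to\infty$ and a constant $c>0$:
\begin{equation}\label{tower}
\begin{aligned}
x_{j+1}\ge\exp(x_j^c)\text{ for large }j\quad&\Longrightarrow\quad\log^*x_j\ge j-O(1),\\
x_{j+1}\le\exp(x_j^c)\text{ for large }j\quad&\Longrightarrow\quad\log^*x_j\le j+O(1).
\end{aligned}
\end{equation}
In the first case $y_j=x_j^{c/2}$ eventually satisfies $y_{j+1}\ge e^{y_j}$. In the second, $y_j=x_j^{2c}$ eventually satisfies $y_{j+1}\le e^{y_j}$. A fixed positive power changes $\log^*$ by $O(1)$, so \eqref{tower} follows.

Below, $P_X$ is the spectral projection of the operator under discussion. Unnumbered constants $c,C>0$ may change from line to line.

\subsection{1D operators}
Let $v:\T=\R/\Z\to\R$ be real analytic, let $\alpha$ be irrational, and consider
\begin{equation}\label{QP}
(H_\theta u)(n)=u(n+1)+u(n-1)+v(\theta+n\alpha)u(n)
\end{equation}
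on $l^2(\Z)$. Let $\mu_\theta$ be the sum of the spectral measures of $\delta_0$ and $\delta_1$.

For $x\in\R$ let $\norm x=\dist(x,\Z)$. The frequency is \emph{Diophantine} if $\norm{k\alpha}\ge ck^{-C}$ for all $k\ge1$. This implies the weaker condition
\[\beta(\alpha):=\limsup_{k\to\infty}\frac1k\ln\frac1{\norm{k\alpha}}=0.\]
The transfer matrices and the complexified Lyapunov exponent are
\[\Phi_n(z,E)=\prod_{l=n}^{1}\begin{pmatrix}E-v(z+l\alpha)&-1\\1&0\end{pmatrix},\quad
L(E,y)=\lim_{n\to\infty}\frac1n\int_\T\ln\norm{\Phi_n(x+iy,E)}dx.\]
Put $L(E)=L(E,0)$. We use three known facts, for real $E$.
\begin{itemize}
\item $L(E)$ is continuous \cite{BJ}.
\item $\frac1n\ln\sup_x\norm{\Phi_n(x+iy,E)}\to L(E,y)$ \cite{Fu}.
\item There is an integer $\omega(E)\ge0$, the \emph{acceleration}, such that $L(E,y)=L(E)+2\pi\omega(E)|y|$ for small $|y|$ \cite{Av}.
\end{itemize}
For an integer $\kappa\ge1$ let
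\[\cE_\kappa=\{E\in\R:\ L(E)>0,\ \omega(E)\le\kappa\}.\]
Convexity of $L(E,\cdot)$ shows that $\omega$ is bounded on bounded sets. Thus a single $\cE_\kappa$ contains all energies in the spectrum with $L(E)>0$.

\begin{mythm}\label{UPPER}
Let $\alpha$ be Diophantine. For every $\theta$, the restriction of $\mu_\theta$ to $\cE_\kappa$ is $\rho_{2\kappa}$-thin.

More generally, let $W$ be a self-adjoint matrix of rank $r\ge0$ with finitely many nonzero entries, and put $K=2\kappa+r$. For every $\theta$, every spectral measure of $H_\theta+W$, restricted to $\cE_\kappa$, is $\rho_K$-thin. If we assume only $\beta(\alpha)=0$, it is $\rho_{K^2}$-thin.
\end{mythm}

A half-line operator with any boundary condition is a direct summand of some $H_\theta+W$ with $r\le2$, so it is covered as well. Some arithmetic assumption is necessary; see Remark \ref{Liouville}.

\begin{mythm}\label{LOWER}
Let $v$ be even and $\alpha$ Diophantine. For a dense set of $\theta$, the restriction of $\mu_\theta$ to each compact subset of $\{E:L(E)>0\}$ is uniformly $\rho_2$-H\"older.
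\end{mythm}

The two theorems match for even potentials when $\kappa=1$. For $v(x)=2\lambda\cos2\pi x$ with $|\lambda|>1$ we have $\cE_1=\R$ \cite{Av}, and we obtain the following.

\begin{mycor}\label{AMO}
Consider the almost Mathieu operator with $|\lambda|>1$ and Diophantine frequency, and let $\xi$ be a gauge. If $\liminf_{t\to0}\xi(t)2^{\log^*(1/t)}=0$, then $\mu_\theta$ is $\xi$-singular for every $\theta$. Otherwise $\mu_\theta$ is $\xi$-continuous for a dense set of $\theta$.
\end{mycor}

We do not know whether the base $2\kappa$ is optimal for $\kappa\ge2$. The next result shows that continuous measures also occur without symmetry.

\begin{mythm}\label{GENERIC}
In \eqref{QP}, let $v$ be Lipschitz and $\alpha$ irrational. If the spectrum is nowhere dense in an open set $U$, then $H_\theta$ has no eigenvalues in $U$ for a residual set of $\theta$.
\end{mythm}

For analytic $v$ and almost every $\alpha$, the spectrum is nowhere dense in $\{L>0\}$ \cite{GS2}; see also \cite{HSY}. For these frequencies, the restriction of $\mu_\theta$ to $\{L>0\}$ is therefore purely singular continuous at a generic phase.

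\subsection{The Anderson model}
On $l^2(\Z^\nu)$, $\nu\ge1$, let
\[(Hu)(x)=\sum_{|y-x|=1}u(y)+V(x)u(x),\qquad H_\lambda=H+\lambda\ip{\delta_0}{\cdot}\delta_0,\]
where $|\cdot|$ is the $l^1$ norm. The $V(x)$ are independent and identically distributed, with a bounded density whose support $\mathcal S$ is compact. The almost sure spectrum is the closure of $\Sigma^\circ=\mathcal S+(-2\nu,2\nu)$. Let $\mu_\lambda$ be the spectral measure of $H_\lambda$ and $\delta_0$, and let $G(x,y;z)=\ip{\delta_x}{(H-z)^{-1}\delta_y}$.

We call an open interval $U$ a \emph{localization interval} if, for some $s\in(0,1)$ and $\gamma>0$,
\begin{equation}\label{FM}
\sup_{E\in U,\ 0<\epsilon<1}\mathbb E\,|G(x,0;E+i\epsilon)|^s\le Ce^{-\gamma|x|}.
\end{equation}
This holds with $U=\R$ when $\nu=1$, and at large disorder for every $\nu$. It implies that $H$ almost surely has pure point spectrum in $U$; see \cite{AM,AW}.

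\begin{mythm}\label{ANDERSON}
Let $U$ be a localization interval that meets the spectrum. Almost surely:
\begin{enumerate}
\item[(i)] for every $\lambda\in\R$, the restriction of $\mu_\lambda$ to $U$ is $\rho_*$-thin;
\item[(ii)] for every nondegenerate compact interval $J\subset U\cap\Sigma^\circ$, there is a dense set of $\lambda$ for which the restriction of $\mu_\lambda$ to $J$ is nonzero and uniformly $\rho_*$-H\"older.
\end{enumerate}
Hence the restrictions of the $\mu_\lambda$ to $U$ are all $\xi$-singular if and only if $\liminf_{t\to0}\xi(t)\log^*(1/t)=0$.
\end{mythm}

\subsection{Quantum dynamics}
A state with continuous spectral measure cannot stay in a finite set. For the operators \eqref{QP} it stays in a set that is only barely infinite.

\begin{mythm}\label{DYN}
Let $v$ be analytic, $\alpha$ Diophantine and $\theta$ arbitrary. For every $\psi\in\Ran P_{\cE_\kappa}$ and $\epsilon>0$ there are a set $S\subset\Z$ and a constant $C$ such that
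\[\sup_{t\in\R}\ \sum_{n\notin S}|(e^{-itH_\theta}\psi)(n)|^2\le\epsilon,\]
and every interval of length $R\ge1$ contains at most $C(2\kappa)^{2\log^*R}$ points of $S$.
\end{mythm}

For a vector with spectral measure $\mu$, the averaged return probability is
\[\mathcal R_\mu(T)=\frac1T\int_0^T\Big|\int e^{-itE}d\mu(E)\Big|^2dt.\]

\begin{mycor}\label{RETURN}
In the setting of Corollary \ref{AMO}, the spectral measure $\mu$ of $\delta_0$ satisfies $\mathcal R_\mu(T)\ge c\,2^{-\log^*T}$ at every phase. In the setting of Theorem \ref{ANDERSON}(ii), the restriction $\mu$ of $\mu_\lambda$ to $J$ satisfies $\mathcal R_\mu(T)\ge c/\log^*T$ whenever it is nonzero. Here $T\ge2$, and $c>0$ depends on $\mu$. In each case the reverse inequality holds, with another constant, for a dense set of parameters.
\end{mycor}

\section{Counting approximate eigenfunctions}\label{sec:count}

In this section $v$ is analytic and $\beta(\alpha)=0$. For integers $R\ge1$ put
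\[d(R)=\max_{1\le k\le R}\ln\frac1{\norm{k\alpha}}.\]
Then $\ln R\le d(R)=o(R)$. If $q_m$ are the continued fraction denominators of $\alpha$, then
\begin{equation}\label{cf}
d(R)=d(q_m)\le\ln(2q_{m+1})\qquad\text{for }q_m\le R<q_{m+1}.
\end{equation}

\begin{mylemma}\label{SINES}
Let $\chi(x)=\ln|2\sin\pi x|$. As $N\to\infty$, uniformly in $x\in\R$ and $m\le N$, the sum $\sum_{l=1}^m\chi(x+l\alpha)$ is at most $o(N)$. After its smallest term is deleted, it is at least $-o(N)$.
\end{mylemma}

\begin{proof}
The functions $\max(\chi,-T)$ are continuous, and their integrals decrease to $\int\chi=0$ as $T\to\infty$. Unique ergodicity gives the upper bound, both for $\chi$ and for $\chi_N=\max(\chi,-d(N))$.

Let $q$ be the largest denominator with $q\le N$. By \eqref{cf}, $\chi_N$ has variation $o(q)$, and its integral is nonnegative. By the Denjoy--Koksma inequality, its sum over $q$ consecutive orbit points is at least $-o(q)$. Add fewer than $q$ terms so that $m$ becomes a multiple of $q$. The added terms contribute at most $o(N)$, so $\sum_{l=1}^m\chi_N(x+l\alpha)\ge-o(N)$. The points $x+l\alpha$ are $e^{-d(N)}$-separated in $\T$. Hence $\chi=\chi_N$ at all of them except possibly the one nearest to $0$, where $\chi_N\le\ln2$.
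\end{proof}

Let $p(a,b)$ be the value at $b$ of the solution of $H_\theta u=Eu$ with $u(a)=0$ and $u(a+1)=1$. Then $p(a,a+n)=p_n(\theta+a\alpha)$, where $p_n$ is analytic and
\[\Phi_n(z,E)=\begin{pmatrix}p_{n+1}(z)&-p_n(z+\alpha)\\p_n(z)&-p_{n-1}(z+\alpha)\end{pmatrix}.\]
For any sequence $f$, with $g=(H_\theta-E)f$, and for $a<n<b$, Green's formula reads
\begin{equation}\label{green}
p(a,b)f(n)=p(n,b)f(a)+p(a,n)f(b)-\sum_{a<m<b}p(a,m\wedge n)\,p(m\vee n,b)\,g(m).
\end{equation}

Fix $E_0\in\cE_\kappa$ and put
\[L_0=L(E_0),\qquad M=2\kappa+1,\qquad\delta=\frac1{6M},\qquad c_0=\frac{\delta L_0}{4M}.\]
Choose $h>0$, inside the strip of analyticity, with $L(E_0,\pm h)\le L_0+2\pi\kappa h$. Put $\eta=\frac18\min(\pi h,\delta L_0)$. There is a compact interval $J$, with $E_0$ in its interior, such that for $E\in J$, $n\ge0$ and $y\in\{0,\pm h\}$,
\begin{equation}\label{unif}
L(E)\ge L_0-\eta,\qquad\sup_x\norm{\Phi_n(x+iy,E)}\le Ce^{n(L_0+2\pi\kappa|y|+\eta)}.
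\end{equation}
Indeed, the second inequality holds strictly at $E_0$, with $C=1$, for one large $n$. It persists for nearby $E$, and submultiplicativity extends it to all $n$. Let
\[\Gamma=2+\max_{E\in J,\,x\in\T}|E-v(x)|,\qquad\text{so that }e^{L_0}\le\Gamma.\]

For the rest of the section, $E\in J$ and $\theta$ are arbitrary, and $N$ exceeds a threshold that depends on neither. By \eqref{unif} we can fix $N'\in\{N-1,N,N+1\}$, depending only on $E$ and $N$, such that
\begin{equation}\label{big}
\sup_{x\in\R}|p_{N'}(x)|\ge\tfrac12e^{(L_0-\eta)N}.
\end{equation}

\begin{mydef}
A site $n$ is \emph{$(E,N)$-singular} if $|p(a,a+N')|\le e^{(1-\delta/2)L_0N}$ for all integers $a$ with $\delta N\le n-a\le(1-\delta)N$. Otherwise it is \emph{$(E,N)$-regular}.
\end{mydef}

\begin{mylemma}\label{REG}
If $n$ is $(E,N)$-regular, then for every sequence $f$,
\[|f(n)|\le e^{-c_0N}\max_{|m-n|\le N}|f(m)|+\Gamma^N\max_{|m-n|\le N}|((H_\theta-E)f)(m)|.\]
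\end{mylemma}

\begin{proof}
Take $a$ that violates the inequality in the definition, and put $b=a+N'$. By \eqref{unif}, $|p(a,n)|$ and $|p(n,b)|$ are at most $Ce^{(1-7\delta/8)L_0N}$. Each coefficient in the sum in \eqref{green} is at most $Ce^{(L_0+\eta)N}$. Now divide \eqref{green} by $p(a,b)$.
\end{proof}

\begin{mylemma}\label{SING}
Let $R\ge N$ and $d(2R)\le c_0N$. An interval of length $R$ contains at most $2\kappa$ sites that are $(E,N)$-singular and at mutual distance at least $N$.
\end{mylemma}

\begin{proof}
Suppose there are $M$ such sites. Fix an even integer $\ell$ with $(1-3\delta)N\le\ell\le(1-2\delta)N-1$. We obtain $M$ disjoint runs of $\ell$ consecutive integers $a$, all in an interval of length $2R$, such that the points $x_a=\theta+a\alpha$ satisfy $|p_{N'}(x_a)|\le e^{(1-\delta/2)L_0N}$. Note that $M\ell\ge(2\kappa+\frac12)N$.

The function $Q(z)=\prod_a2\sin\pi(z-x_a)$ is $1$-periodic. For real $x$ it satisfies
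\begin{align*}
|Q(x)|+|Q(x)\cot\pi(x-x_a)|&\le e^{o(N)},\\
|Q'(x_a)|&\ge e^{-Mc_0N-o(N)},\\
|Q(x\pm ih)|&\ge e^{\pi hM\ell-o(N)}.
\end{align*}
The first bound follows from Lemma \ref{SINES}, since omitting one factor splits a run in two. The second follows from the same lemma, because the smallest factor in a run not containing $a$ is at least $e^{-d(2R)}$. The third follows from unique ergodicity and $\int_\T\ln|2\sin\pi(x\pm ih)|\,dx=\pi h$.

Integrate $\pi\cot\pi(z-x)\,p_{N'}(z)/Q(z)$ over the boundary of the cylinder $\{|\IM z|<h\}/\Z$. The residue theorem gives, for real $x$ other than the $x_a$,
\[|p_{N'}(x)|\le C|Q(x)|\sup_{|\IM z|=h}\left|\frac{p_{N'}(z)}{Q(z)}\right|+\pi\sum_a\left|\frac{p_{N'}(x_a)}{Q'(x_a)}\right||Q(x)\cot\pi(x-x_a)|.\]
By \eqref{unif} and the bounds on $Q$, the right side is at most
\[e^{(L_0+\eta-\pi h/2)N+o(N)}+e^{(1-\delta/4)L_0N+o(N)}\le e^{(L_0-2\eta)N+o(N)}.\]
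This contradicts \eqref{big}.
\end{proof}

\begin{mycor}\label{BARRIER}
There is $c_1>0$ such that, for all large $R$, all $E\in J$ and all $\theta$, every interval of length $R$ contains sites $a<b$ with $|p(a,b)|\ge e^{4c_1R}$.
\end{mycor}

\begin{proof}
We may assume that $R$ is an integer. Let $N=\lfloor R/(4M)\rfloor$. For large $R$ we have $d(2R)\le c_0N$. The middle third of the interval contains $M$ sites spaced $N$ apart, and by Lemma \ref{SING} one of them is regular. This provides $a$ and $b=a+N'$.
\end{proof}

The next theorem plays the role of Minami's estimate. It has no exceptional phases.

\begin{mythm}\label{MULT}
Let $R\ge N$ and $d(4R)\le c_0N$. Let $\mathcal V$ be a space of sequences supported in $[-R,R]$ such that
\[\norm{(H_\theta-E)f}_1\le\Gamma^{-2N}\norm f_\infty\qquad\text{for all }f\in\mathcal V.\]
Then $\dim\mathcal V\le2\kappa$.
\end{mythm}

\begin{proof}
Otherwise we may assume $\dim\mathcal V=M$. Take any basis, and choose sites $n_1<\dots<n_M$ that maximize the modulus of the determinant of its values. Cramer's rule gives $f_1,\dots,f_M\in\mathcal V$ with
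\[f_i(n_k)=\delta_{ik},\qquad\norm{f_i}_\infty=1.\]
By Lemma \ref{REG} applied to $f_i$, each $n_i$ is $(E,N)$-singular.

Let $i<k$, put $g_i=(H_\theta-E)f_i$, and consider $w(n)=f_i(n)f_k(n+1)-f_i(n+1)f_k(n)$. This sequence has finite support, and
\[w(n)-w(n-1)=f_i(n)g_k(n)-f_k(n)g_i(n).\]
Hence $|w|\le2\Gamma^{-2N}$ everywhere. We have $f_k(n_i)=0$ and $f_k(n_i+1)=w(n_i)$. Iterating the equation $(H_\theta-E)f_k=g_k$ to the right of $n_i$ gives
\[1=|f_k(n_k)|\le2\Gamma^{-2N}\Gamma^{n_k-n_i}.\]
So $n_k-n_i\ge N$. This contradicts Lemma \ref{SING}.
\end{proof}

\section{Proof of Theorem \ref{UPPER}}\label{sec:upper}

Countably many of the intervals $J$ of Section \ref{sec:count} cover $\cE_\kappa$, so we fix one of them. Write $\tilde H=H_\theta+W$. For an integer $B\ge1$, let $X_B$ be the set of $E\in J$ for which $\tilde Hu=Eu$ has a solution with
\[|u(n)|\le B(1+|n|)\ \text{ for all }n,\qquad\max_{|n|\le B}|u(n)|\ge1.\]
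Taking pointwise limits of solutions shows that $X_B$ is compact. By the expansion in generalized eigenfunctions (see \cite{AW}), every spectral measure of $\tilde H$, restricted to $J$, is carried by $\bigcup_BX_B$. We fix $B$ and estimate $\cN(X_B,t)$.

\begin{mylemma}\label{QUASI}
For all large $R$ and all $E\in X_B$, there is a unit vector $f_E$ supported in $[-R,R]$ with $\|(\tilde H-E)f_E\|\le e^{-c_1R}$.
\end{mylemma}

\begin{proof}
By Corollary \ref{BARRIER} there are $a<b$ in $[R/2,R]$ with $|p(a,b)|\ge e^{2c_1R}$. For large $R$ they lie to the right of $B$ and of the support of $W$. Replace $u(n)$ by $u(a)p(n,b)/p(a,b)$ for $a\le n\le b$, and by $0$ for $n>b$. By \eqref{green}, this subtracts $u(b)p(a,n)/p(a,b)$ from $u$ on $[a,b]$. The equation now fails only at $a$ and $b$, with errors $-u(b)/p(a,b)$ and $u(a)/p(a,b)$. Do the same on the left. The resulting vector has norm at least $1$, and the error has norm at most $2B(1+R)e^{-2c_1R}$. Normalize it.
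\end{proof}

Fix an integer $A\ge1$ with $e^{-c_1A}\le\Gamma^{-8}$. Starting from a large $N_0$, define
\begin{equation}\label{scales}
N_{j+1}=\max\{N:\ d(4AN)\le c_0N_j\},\qquad\epsilon_j=\Gamma^{-4N_j}.
\end{equation}
Since $d(R)=o(R)$, we have $N_{j+1}\ge2N_j$.

\begin{mylemma}\label{TREE}
Every Borel subset of $X_B$ of diameter at most $\epsilon_j$ can be partitioned into at most $K=2\kappa+r$ Borel sets of diameter at most $\epsilon_{j+1}$.
\end{mylemma}

\begin{proof}
Cover the closure of the set greedily from the left by closed intervals of length $\epsilon_{j+1}$. If more than $K$ intervals are needed, we obtain $E_1,\dots,E_{K+1}\in X_B$ with $\epsilon_{j+1}\le|E_i-E_k|\le\epsilon_j$ for $i\ne k$.

Put $R=AN_{j+1}$, so that $e^{-c_1R}\le\epsilon_{j+1}^2$, and take the vectors $f_{E_i}$ of Lemma \ref{QUASI}. Self-adjointness gives
\[|E_i-E_k|\,|\ip{f_{E_i}}{f_{E_k}}|\le2\epsilon_{j+1}^2.\]
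Thus their Gram matrix is close to the identity. Their span has dimension $K+1$, and $\|(\tilde H-E_1)f\|\le C\epsilon_j\norm f$ on it.

Let $\mathcal V$ be the intersection of this span with $\ker W$. Then $\dim\mathcal V\ge2\kappa+1$. Also $R\le e^{d(R)}\le e^{c_0N_j}\le\Gamma^{N_j}$. So for $f\in\mathcal V$,
\[\norm{(H_\theta-E_1)f}_1\le CR\,\epsilon_j\norm f_\infty\le\Gamma^{-2N_j}\norm f_\infty.\]
This contradicts Theorem \ref{MULT} with $N=N_j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{UPPER}]
Lemma \ref{TREE} gives nested partitions $\cP_j$ of $X_B$ into at most $CK^j$ Borel sets of diameter at most $\epsilon_j$. Hence
\begin{equation}\label{cover}
\cN(X_B,t)\le CK^{j+1}\qquad\text{for }\epsilon_{j+1}\le t<\epsilon_j.
\end{equation}
If $\alpha$ is Diophantine, then $d(R)=O(\ln R)$, so $N_{j+1}\ge e^{cN_j}$. By \eqref{tower},
\begin{equation}\label{height}
j\le\log^*N_j+O(1).
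\end{equation}
Since $N_j\le1/t$ in \eqref{cover}, we get $\cN(X_B,t)\le CK^{\log^*(1/t)}$.

Now assume only $\beta(\alpha)=0$. Put $R=4A(N_{j+1}+1)$ and let $q_m\le R<q_{m+1}$. Maximality in \eqref{scales} gives $d(R)>c_0N_j$, so $2q_{m+1}\ge e^{c_0N_j}$ by \eqref{cf}. On the other hand, $d(q_{m+1}-1)=d(R)\le c_0N_{j+1}$ for large $j$. Therefore
\[N_{j+2}\ge\left\lfloor\frac{q_{m+1}-1}{4A}\right\rfloor\ge e^{cN_j}.\]
It follows that $j\le2\log^*N_j+O(1)$, and $\cN(X_B,t)\le CK^{2\log^*(1/t)}$.
\end{proof}

\section{Proof of Theorem \ref{LOWER}}\label{sec:lower}

We use phases for which there are integers $3\le k_1<k_2<\cdots$ with
\begin{equation}\label{res}
\norm{2\theta+k_j\alpha}\le e^{-k_j^3},\qquad k_j^3\le k_{j+1}\le e^{k_j^4}.
\end{equation}
Such phases are dense. Indeed, since $\alpha$ is Diophantine, any $t^{-C}$ consecutive multiples of $\alpha$ are $t$-dense in $\T$ for small $t$. Given an interval of phases of length $e^{-k_j^3}$, with $k_j$ large, we can therefore choose $k_{j+1}$ in the stated range so that its middle third contains a solution of $2\theta+k_{j+1}\alpha\in\Z$. The interval of length $e^{-k_{j+1}^3}$ centered at that solution is the next member of a nested sequence. The sequence can be started inside any open set.

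\begin{proof}[Proof of Theorem \ref{LOWER}]
Fix $\theta$ as in \eqref{res} and a compact set $X\subset\{L>0\}$. Finitely many intervals $J$ cover $X$, so Corollary \ref{BARRIER} holds uniformly on $X$, and we may use one value of $\Gamma$. We claim that
\begin{equation}\label{claim}
\mu_\theta(I)\le C2^{-j}\qquad\text{if }I\text{ meets }X\text{ and }|I|\le e^{-k_j^3}.
\end{equation}
This proves the theorem, because $\log^*e^{k_{j+1}^3}\le j+O(1)$ by \eqref{tower} and \eqref{res}.

Let $E\in I\cap X$, $n_0\in\{0,1\}$ and $\sigma=\norm{P_I\delta_{n_0}}^2$. We may assume $\sigma\ge2^{-j}$. The unit vector $f=\sigma^{-1/2}P_I\delta_{n_0}$ satisfies $|f(n_0)|^2=\sigma$ and $\norm{(H_\theta-E)f}\le|I|$. Let $m_i$ be the norm of $f$ in $l^2([-k_i^2,k_i^2])$. Then $m_i^2\ge\sigma\ge2^{-j}$.

Fix $i$ with $i_0<i\le j$, where $i_0$ is large and independent of $I$ and $j$, and write $k=k_i$. Choose $\theta'$ with $2\theta'+k\alpha\in\Z$ and $|\theta'-\theta|\le e^{-k^3}$. Since $v$ is even, $H_{\theta'}$ commutes with the reflection $n\mapsto k-n$. On $[-k^2,k^2]$ we have
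\[|(H_{\theta'}-E)f|\le|I|+Ce^{-k^3}m_i\le Ce^{-k^3/2}m_i.\]
Let $u$ solve $H_{\theta'}u=Eu$ and agree with $f$ at $0$ and $1$. On $[-k^2,k^2]$,
\[|u-f|\le C\Gamma^{k^2}e^{-k^3/2}m_i\le e^{-2k}m_i.\]

The sequences $u_\pm(n)=\frac12(u(n)\pm u(k-n))$ are solutions, bounded by $2m_i$ on $[0,k^2]$. Let $w$ be their Wronskian. For the phase $\theta'$ and all $a<b$,
\[w\,p(a,b)=u_+(a)u_-(b)-u_+(b)u_-(a).\]
Corollary \ref{BARRIER}, applied to $[0,k^2]$, gives $|w|\le8m_i^2e^{-ck^2}$.

Put $l=\lfloor k/2\rfloor$ and $U_\pm=(u_\pm(l),u_\pm(l+1))$. If $k$ is odd, $U_+$ and $U_-$ are multiples of $(1,1)$ and $(1,-1)$. If $k$ is even, they are multiples of $(2,E-v(\theta'+l\alpha))$ and $(0,1)$. In both cases $|w|\ge c|U_+||U_-|$. So one of $U_\pm$ has norm at most $Cm_ie^{-ck^2/2}$, and the corresponding solution is at most $e^{-2k}m_i$ on $[-k,k]$. Consequently
\[\big||f(k-n)|-|f(n)|\big|\le4e^{-2k}m_i\qquad\text{for }|n|\le k.\]

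The interval $[-k_{i-1}^2,k_{i-1}^2]$ and its reflection are disjoint subsets of $[-k^2,k^2]$. The norm of $f$ on the reflection is at least $m_{i-1}-e^{-k}m_i$. Hence
\[(1+2e^{-k_i})\,m_i^2\ge2m_{i-1}^2.\]
The product of the factors $1+2e^{-k_i}$ converges, so $1\ge m_j^2\ge c\,2^{j-i_0}\sigma$. This proves \eqref{claim}.
\end{proof}

\begin{Remark}\label{Liouville}
Theorem \ref{UPPER} fails for some Liouville frequencies. Suppose $q_n^2\le\ln q_{n+1}\le2q_n^2$ for large $n$. Let $|I|\le1/q_{n+1}$ and let $f\in\Ran P_I$ be a unit vector. For small $c$, on $[-3cq_n^2,3cq_n^2]$ the vector $f$ is within $e^{-q_n^2/2}$ of a solution $u$ of a $q_n$-periodic equation. Put $U(m)=(u(m),u(m+1))$. Gordon's inequality \cite{Go1} states that $\max(|U(-P)|,|U(P)|,|U(2P)|)\ge\frac12|U(0)|$ for every period $P$. Summing its square over $P=lq_n$, $l\le cq_n$, gives $|f(0)|^2+|f(1)|^2\le C/q_n$. Hence $\mu_\theta(I)\le C/q_n$. If also $|I|>1/q_{n+2}$, then $\ln\ln(1/|I|)\le5q_n^2$. So every $\mu_\theta$ is uniformly $(\ln\ln(1/t))^{-1/2}$-H\"older.
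\end{Remark}

\section{One-parameter perturbations: general results}\label{sec:general}

Let $A_y$, for $y$ in a compact interval $Y$, be bounded self-adjoint operators with $\norm{A_y-A_{y'}}\le C_0|y-y'|$. Let $\mu_y$ be the spectral measure of a fixed unit vector, and put $D_y(E)=\mu_y((-\infty,E])$. For $\eta>0$,
\begin{equation}\label{levy}
D_y(E)\le D_{y'}(E+\eta)+CC_0|y-y'|/\eta.
\end{equation}
To see this, take a smooth $\phi$ with $1_{(-\infty,0]}\le\phi\le1_{(-\infty,1]}$. The Fourier transform of $\phi'$ is integrable, so Duhamel's formula gives $\norm{\phi(A)-\phi(A')}\le C\norm{A-A'}$. Apply this to $(A_y-E)/\eta$ and $(A_{y'}-E)/\eta$.

\begin{mydef}
An interval $(a,b]$ \emph{$\delta$-straddles} the level $s$ at $y$ if $D_y(a)<s-\delta$ and $D_y(b)>s+\delta$.
\end{mydef}

The next lemma says that a heavy atom which moves with $y$ has to break up when it crosses an energy where the measure is always small.

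\begin{mylemma}\label{SPLIT}
Let $\delta,\eta>0$ and $b_0\le\dots\le b_m$. Suppose that
\begin{enumerate}
\item[(a)] $\mu_y([b_i-2\eta,b_i+2\eta])\le\delta$ for all $i$ and all $y\in Y$;
\item[(b)] $\int_Y\mu_y([b_{i-1},b_i])\,dy\le\delta|Y|$ for all $i\ge1$.
\end{enumerate}
Then for each $s$ there is a closed interval $Y'\subset Y$ of length $\min(|Y|,c\delta\eta)$ such that, at $y\in Y'$, no interval of length at most $\eta/3$ meeting $[b_0,b_m]$ $2\delta$-straddles $s$. The constant $c\in(0,1)$ depends only on $C_0$.
\end{mylemma}

\begin{proof}
Suppose that at every $y\in Y$ some interval $I_y$ of length at most $\eta$, meeting $[b_0,b_m]$, $\delta$-straddles $s$. Then $\mu_y(I_y)>2\delta$. By (a), $I_y$ is disjoint from each $[b_i-\eta,b_i+\eta]$.

The average of $D_y$ over $[b_i-\eta,b_i+\eta]$ is continuous in $y$. It is less than $s$ if $b_i$ lies to the left of $I_y$, and greater than $s$ otherwise. Since $Y$ is connected, each $b_i$ stays on one side. So all the $I_y$ lie in the same interval $[b_{i-1},b_i]$, which contradicts (b).

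Hence there is $y_0\in Y$ at which no such interval exists. Let $|y-y_0|\le c\delta\eta$. If $(a,b]$ $2\delta$-straddles $s$ at $y$, then by \eqref{levy} the interval $(a-\eta/3,b+\eta/3]$ $\delta$-straddles $s$ at $y_0$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{GENERIC}]
Take $A_y=H_y$ and the vector $\delta_0$. Fix a compact interval $J\subset U$ and rational numbers $s$ and $\delta>0$. Let $Y\subset[0,1]$ be any nondegenerate closed interval. The spectrum does not depend on $y$, and the density of states $\int_\T\mu_y\,dy$ has no atoms. So there are points $b_i$ outside the spectrum that satisfy (b), with $J\subset[b_0,b_m]$. Condition (a) holds for small $\eta$.

By Lemma \ref{SPLIT}, the set of $y$ for which some $E\in J$ has $D_y(E-)<s-2\delta$ and $D_y(E)>s+2\delta$ is nowhere dense. Taking a countable union over $s$, $\delta$ and $J$, we see that $\mu_y$ has no atom in $U$ for a residual set of $y$. Finally, an eigenvalue of $H_\theta$ is an atom of $\mu_y$ for $y=\theta$ or for $y=\theta+\alpha$.
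\end{proof}

We next prove a quantitative form of the theorem of Gordon \cite{Go2} and of del Rio, Makarov and Simon \cite{DMS}. Let $A$ be bounded and self-adjoint, let $\varphi$ be a unit vector, and put $A_\lambda=A+\lambda\ip\varphi\cdot\varphi$. Let $\mu_\lambda$ be the spectral measure of $\varphi$, and $F_\lambda(z)=\int(E-z)^{-1}d\mu_\lambda(E)$. Recall from \cite{SW} that
\begin{equation}\label{rankone}
\IM F_\lambda=\frac{\IM F_0}{|1+\lambda F_0|^2}\le\frac1{\lambda^2\IM F_0},\qquad\int_\R\mu_\lambda(X)\,d\lambda=|X|.
\end{equation}

\begin{mythm}\label{GDMS}
Let $J$ be a nondegenerate compact interval. Suppose that, for some $m$, all sufficiently short intervals $I$ in a neighborhood of $J$ satisfy $\mu_0(I)\ge1/\exp_m(1/|I|)$. Then for a dense set of $\lambda$ the restriction of $\mu_\lambda$ to $J$ is nonzero and uniformly $\rho_*$-H\"older.
\end{mythm}

\begin{proof}
The cyclic subspace of $\varphi$ does not depend on $\lambda$, and neither does the essential spectrum on that subspace. So $\mu_\lambda(J)>0$ for every $\lambda$.

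Let $I$ be an interval with $\eta\le|I|\le1$. By the pigeonhole principle some $b\in I$ has $\mu_0([b-\eta,b+\eta])\ge\eta\mu_0(I)$. Then $\IM F_0(b+2i\eta)\ge\frac25\mu_0(I)$, and \eqref{rankone} gives
\begin{equation}\label{wall}
\mu_\lambda([b-2\eta,b+2\eta])\le4\eta\IM F_\lambda(b+2i\eta)\le\frac{10\eta}{\lambda^2\mu_0(I)}.
\end{equation}

Let $Y_1$ be a sufficiently short closed interval around any prescribed nonzero number. We construct nested closed intervals $Y_j$ of lengths $\ell_j\le1/j$. Given $Y_j$, put
\[\delta_j=\frac1j,\qquad\eta_j=\frac1{\exp_{m+2}(1/\ell_j)},\qquad s_j=\frac j{2^l}-1\quad\text{for }2^l\le j<2^{l+1}.\]
Cover $J$ by consecutive intervals $I$ of length $\delta_j\ell_j/2$, and add one more at each end. Each of them has $\mu_0(I)\ge1/\exp_{m+1}(1/\ell_j)$. In each choose a point $b$ as in \eqref{wall}, with $\eta=\eta_j$. These points satisfy (a) of Lemma \ref{SPLIT} by \eqref{wall}, and (b) by \eqref{rankone}. The lemma, applied with $s=s_j$, gives $Y_{j+1}$ with $\ell_{j+1}=c\eta_j/j$. In particular
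\[\log^*(3/\eta_j)\le(m+3)j+O(1).\]

Let $\lambda\in\bigcap_jY_j$, and let $(a,b]$ meet $J$ and have length at most $\eta_j/3$, where $j\ge2$. Choose $l$ with $2^{l+1}\le j<2^{l+2}$. The levels $s_i$ with $2^l\le i<2^{l+1}$ are all the multiples of $2^{-l}$ in $[0,1)$. By construction, $(a,b]$ does not $2^{1-l}$-straddle any of them at $\lambda$. Therefore
\[\mu_\lambda((a,b])\le5\cdot2^{-l}\le20/j.\]
Taking the largest admissible $j$ gives $\mu_\lambda((a,b])\le C\rho_*(b-a)$.
\end{proof}

\section{Proof of Theorem \ref{ANDERSON}}\label{sec:anderson}

Let $H_\lambda^R$ be the restriction of $H_\lambda$ to $\Lambda_R=[-R,R]^\nu\cap\Z^\nu$. Put $n=|\Lambda_R|$, and denote the eigenvalues by $e_1\le\dots\le e_n$. Minami's estimate \cite{Mi} says that $H_0^R$ has two eigenvalues in a given interval $I$ with probability at most $C(n|I|)^2$.

This alone would lead to the gauge $\rho_2$. To reach $\rho_*$ we show that one parameter can close only boundedly many gaps at a time, anywhere in the spectrum.

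\begin{mylemma}\label{GAPS}
There is $D=D(\nu)$ such that, almost surely, for all large $R$ and all $|\lambda|\le R$, at most $4^\nu$ of the gaps $e_{i+1}-e_i$ of $H_\lambda^R$ have length at most $R^{-D}$.
\end{mylemma}

\begin{proof}
Put $K=4^\nu+1$, $\eta=n^{-4}$, $\tau=n^{-10}$ and $\epsilon=n^{-K-53}$. By Minami's estimate, outside an event of probability $Cn^2\eta=Cn^{-2}$, all gaps of $H_0^R$ exceed $3\eta$. Interlacing then gives, for every $\lambda$,
\begin{equation}\label{notriple}
e_{i+2}-e_i>3\eta\qquad\text{for all }i.
\end{equation}

Fix indices $i_1<\dots<i_K$. Let $\cB$ be the set of potentials $V\in\R^{\Lambda_R}$ for which \eqref{notriple} holds and $e_{i_k+1}-e_{i_k}\le\epsilon$ for all $k$. For $V\in\cB$, these $K$ pairs of eigenvalues are disjoint, and each is at distance more than $2\eta$ from the remaining eigenvalues. Let $\psi_k,\psi_k'$ be real orthonormal eigenvectors for $e_{i_k},e_{i_k+1}$. Put
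\[\Psi_k=\psi_k+i\psi_k',\qquad Z(x)=(\Psi_k(x)^2)_{k=1}^K\in\C^K,\]
and give $\C^K$ the maximum norm. Note that $\sum_x|Z_k(x)|=2$ for each $k$.

\emph{Step 1.} We claim that there are sites $x,y$ with
\begin{equation}\label{rank2}
\norm{t_1Z(x)+t_2Z(y)}\ge\tfrac13\tau|t|\qquad\text{for all }t\in\R^2,
\end{equation}
where $|t|=|t_1|+|t_2|$. Choose $x$ to maximize $\norm{Z(x)}$, so that $\norm{Z(x)}\ge2/n$.

Suppose that for every $y$ there is a real $w(y)$ with $\norm{Z(y)-w(y)Z(x)}\le\tau$. Then $|w(y)|\le2$. Summing over $y$ gives $2\le2n|Z_k(x)|+n\tau$, so $|Z_k(x)|\ge1/(2n)$ for every $k$. Hence $\Psi_k(y)/\Psi_k(x)$ is within $\sqrt{2n\tau}$ of one of the two square roots of $w(y)$. Since $K>2^{2\nu}$, two indices $k\ne l$ select the same root at every neighbor $y$ of $x$. The eigenvalue equations at $x$ give
\[\Big|e_{i_k}-V(x)-\sum_{y\in\Lambda_R,\ |y-x|=1}\frac{\Psi_k(y)}{\Psi_k(x)}\Big|\le\epsilon\frac{|\psi_k'(x)|}{|\Psi_k(x)|}\le\epsilon,\]
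and likewise for $l$. So $|e_{i_k}-e_{i_l}|\le2\epsilon+4\nu\sqrt{2n\tau}<\eta$ for large $n$, which is impossible.

Thus some $Z(y)$ is at distance more than $\tau$ from $\R Z(x)$. For this $y$ the left side of \eqref{rank2} is at least $\tau|t_2|$. It is also at least $\tau(|t_1|-|t_2|)$, because $\norm{Z(x)}\ge\max(\tau,\norm{Z(y)})$. These two bounds give \eqref{rank2}.

\emph{Step 2.} The compression of the potential $t_1\delta_x+t_2\delta_y$ to the span of $\psi_k,\psi_k'$ is a real symmetric $2\times2$ matrix. Its eigenvalues differ by exactly $|t_1Z_k(x)+t_2Z_k(y)|$. In particular, \eqref{rank2} depends only on the spectral projections, and the set $\cB_{x,y}$ of $V\in\cB$ that satisfy it is Borel.

Let $V\in\cB_{x,y}$ and $V'=V+t_1\delta_x+t_2\delta_y\in\cB$, with $|t|\le c\tau\eta$. By the Schur complement formula, the $k$th pair of eigenvalues for $V'$ differs by $O(|t|^2/\eta)$ from the eigenvalues of the compression of the perturbed operator to that span. The $k$th gap is at most $\epsilon$ for both $V$ and $V'$, and this holds for every $k$. Therefore
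\[\tfrac13\tau|t|\le2\epsilon+C|t|^2/\eta.\]
For small $c$ this forces $|t|\le12\epsilon/\tau$.

Now fix $\lambda$ and all coordinates other than $x$ and $y$. The two remaining coordinates range over a square of bounded size. We have shown that the section of $\cB_{x,y}$ in this square is covered by $C(\tau\eta)^{-2}$ sets of diameter at most $12\epsilon/\tau$. Summing over $x$ and $y$,
\[\mathbb P(V+\lambda\delta_0\in\cB)\le Cn^2\tau^{-4}\eta^{-2}\epsilon^2=Cn^{50}\epsilon^2.\]

\emph{Step 3.} Sum over the at most $n^K$ choices of indices, and over an $\epsilon/4$-net of $\lambda\in[-R,R]$. The total is at most $Cn^{K+51}\epsilon=Cn^{-2}$. If some $|\lambda|\le R$ produces $K$ gaps of length at most $\epsilon/2$, then the nearest point of the net produces $K$ gaps of length at most $\epsilon$. Since $\sum_Rn^{-2}<\infty$, the Borel--Cantelli lemma completes the proof.
\end{proof}

\begin{mylemma}\label{APPROX}
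There is $c>0$ such that the following holds almost surely, for every $\lambda$. For $\mu_\lambda$-almost every $E\in U$ we have $\dist(E,\sigma(H_\lambda^R))\le e^{-cR}$ for all large $R$.
\end{mylemma}

\begin{proof}
Fix a compact interval $J$ inside a bounded open interval $U'\subset U$. Countably many such choices suffice. By \eqref{FM}, almost surely
\[\sum_xe^{\gamma|x|/2}\int_{U'}\int_0^1|G(x,0;E+i\epsilon)|^s\,d\epsilon\,dE<\infty.\]
The function $|G(x,0;\cdot)|^s$ is subharmonic. So for $z=E+i\epsilon$, with $E\in J$ and $\epsilon$ small, we have $|G(x,0;z)|\le C\epsilon^{-2/s}e^{-\gamma|x|/2}$.

Let $G_\lambda$ and $G_\lambda^R$ be the Green's functions of $H_\lambda$ and $H_\lambda^R$. Both are bounded by $1/\epsilon$, and $G_\lambda(x,0;z)=G(x,0;z)(1-\lambda G_\lambda(0,0;z))$. The resolvent identity across the boundary of $\Lambda_R$ now gives
\[|G_\lambda(0,0;z)-G_\lambda^R(0,0;z)|\le C_\lambda R^\nu\epsilon^{-2-2/s}e^{-\gamma R/2}.\]
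Take $\epsilon=e^{-4cR}$ with $c=c(s,\gamma)$ small. Then the right side is at most $\epsilon^{1/2}$ for large $R$.

If $E\in J$ and $\dist(E,\sigma(H_\lambda^R))>e^{-cR}=\epsilon^{1/4}$, then $\IM G_\lambda^R(0,0;z)\le\epsilon^{1/2}$. Hence
\[\mu_\lambda([E-\epsilon,E+\epsilon])\le2\epsilon\IM G_\lambda(0,0;z)\le4\epsilon^{3/2}.\]
The set of such $E$ is covered by $C/\epsilon$ of these intervals, so its $\mu_\lambda$-measure is at most $Ce^{-2cR}$. Apply the Borel--Cantelli lemma to $\mu_\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ANDERSON}(i)]
Fix a potential for which Lemmas \ref{GAPS} and \ref{APPROX} hold, and fix $\lambda$. The restriction of $\mu_\lambda$ to $U$ is carried by the union, over large $R_0$, of the compact sets
\[X=\{E:\ \dist(E,\sigma(H_\lambda^R))\le e^{-cR}\text{ for all }R\ge R_0\}.\]
Put $R_{j+1}=\lceil\exp(R_j^{1/2})\rceil$ and $t_j=2e^{-cR_j}$. Then $t_j+t_{j+1}\le R_{j+1}^{-D}$.

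Cover $X$ by $\cN(X,t_j)$ intervals of length $t_j$, and enlarge each by $t_{j+1}/2$ on both sides. An eigenvalue of $H_\lambda^{R_{j+1}}$ in an enlarged interval is either the first one there, or the right endpoint of a gap of length at most $R_{j+1}^{-D}$. By Lemma \ref{GAPS}, the enlarged intervals contain at most $\cN(X,t_j)+4^\nu$ eigenvalues in total. Every point of $X$ is within $t_{j+1}/2$ of one of them. Thus
\[\cN(X,t_{j+1})\le\cN(X,t_j)+4^\nu.\]
By \eqref{tower}, $\cN(X,t)\le C_X+4^\nu\log^*(1/t)$.
\end{proof}

Part (ii) follows from Theorem \ref{GDMS} and the next lemma, applied to intervals with rational endpoints.

\begin{mylemma}\label{MASS}
Let $J\subset U\cap\Sigma^\circ$ be a compact interval. Almost surely, all sufficiently short intervals $I\subset J$ satisfy $\mu_0(I)\ge1/\exp_3(1/|I|)$.
\end{mylemma}

\begin{proof}
Let $\sigma_x$ be the spectral measure of $H$ and $\delta_x$, so that $\sigma_0=\mu_0$. Fix an interval $I\subset J$ of small length $t$, with center $E$. Put
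\[R=\lceil\exp(t^{-3\nu-2})\rceil,\qquad\tau=\exp(-R^{\nu+2}).\]

We first find spectral mass in $I$ somewhere in $\Lambda_R$. Lebesgue points at which the density is positive are dense in $\mathcal S$. So finitely many intervals $v_i+(-2\nu,2\nu)$ cover $J$, where $\mathbb P(|V(0)-v_i|\le t/8)\ge ct$ for small $t$. Choose $i$ with $|E-v_i|<2\nu$. On a given cube of side $\lceil t^{-3}\rceil$, the potential stays within $t/8$ of $v_i$ with probability at least $\exp(-t^{-3\nu-1})$. By independence, $\Lambda_R$ contains such a cube with probability at least $1-t^2$. A normalized plane wave of energy $E-v_i$, cut off to this cube, is a vector $f$ with $\norm{(H-E)f}\le Ct^{3/2}+t/8\le t/4$. Hence
\begin{equation}\label{trace}
\sum_{x\in\Lambda_R}\sigma_x(I)\ge\norm{P_If}^2\ge\tfrac34.
\end{equation}

We now transfer this mass to the origin. Let $g_x(z)=G(0,x;z)/G(x,x;z)$. Then $g_0=1$, and for $x\ne0$,
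\[g_x(z)=-\sum_{|y-x|=1}G^{(x)}(0,y;z),\]
where $G^{(x)}$ is the Green's function with the site $x$ removed. So $g_x$ does not depend on $V(x)$. It is the Borel transform of a signed measure of total variation at most $2\nu$, supported in a deterministic interval $[-2b,2b]\supset J$. The Neumann series shows that $z^{|x|}g_x(z)$ tends, as $z\to\infty$, to the number of shortest lattice paths from $0$ to $x$.

Substitute $z=b(w+1/w)$ with $|w|<1$. For $|E'|\le2b$, the function $b(1/w-w)/(z-E')$ has positive real part and equals $1$ at $w=0$. By Kolmogorov's theorem, $(1-w^2)g_x$ is therefore bounded in the Hardy space $H^{1/2}$ of the disc, uniformly in $x$ and $V$. So $g_x$ is uniformly bounded in $H^{1/4}$. Its first nonzero Taylor coefficient is at least $b^{-|x|}$. By Jensen's inequality, the integral of $\ln^-|g_x|$ over the circle is at most $C(1+|x|)$. It follows that for $x\in\Lambda_R$ the set
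\[Y_x=\{E'\in J:\ \limsup_{\epsilon\downarrow0}|g_x(E'+i\epsilon)|\le\tau\}\]
has Lebesgue measure at most $CR/\ln(1/\tau)$. Averaging over $V(x)$ with \eqref{rankone} gives
\[\mathbb E\sum_{x\in\Lambda_R}\sigma_x(Y_x)\le C/R\le t^2.\]
So this sum is at most $\frac14$ with probability at least $1-4t^2$.

At an atom $E'$ of $\sigma_x$ we have $g_x(E'+i0)=\ip{\delta_0}{P_{\{E'\}}\delta_x}/\sigma_x(\{E'\})$. By the Cauchy--Schwarz inequality, $|g_x(E'+i0)|^2\sigma_x(\{E'\})\le\sigma_0(\{E'\})$. The spectrum in $U$ is pure point, so $\tau^2\sigma_x(I\setminus Y_x)\le\sigma_0(I)$. Together with \eqref{trace}, this shows that with probability at least $1-5t^2$,
\[\sigma_0(I)\ge\frac{\tau^2}{2|\Lambda_R|}\ge\frac1{\exp_2(t^{-3\nu-3})}.\]
There are $O(1/t)$ dyadic intervals of length $t$ in $J$, so the failure probabilities are summable over all dyadic intervals. Every interval contains a dyadic interval of at least a quarter of its length, and the lemma follows.
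\end{proof}

\section{Dynamical bounds}\label{sec:dyn}

\begin{proof}[Proof of Theorem \ref{DYN}]
We use the notation of Section \ref{sec:upper} with $W=0$, so that $K=2\kappa$. Up to an arbitrarily small error, $\psi$ is a finite sum of vectors, each in the range of some $P_{X_B}$. These ranges are invariant under the evolution, and the required counting bound is preserved by finite unions. So it suffices to find, for one set $X_B$ and any $\epsilon>0$, a set $S$ that obeys the counting bound and satisfies $\norm{1_{\Z\setminus S}P_{X_B}}\le\epsilon$.

For each nonempty $X\in\cP_j$ choose $E_X\in X$, and let $S(X)$ be the set of $(E_X,N_j)$-singular sites. Lemma \ref{REG} gives
\begin{equation}\label{leak}
\norm{1_{\Z\setminus S(X)}P_X}\le\sqrt{2N_j+1}\,\big(e^{-c_0N_j}+\Gamma^{N_j}\epsilon_j\big)\le e^{-cN_j}.
\end{equation}
Fix a large $j_0$. For $j\ge j_0$ and $X\in\cP_j$, let $T(X)$ be the intersection of the sets $S(X')$, where $X'$ runs over the members of $\cP_{j_0},\dots,\cP_j$ that contain $X$. Put
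\[S_j=\bigcup_{X\in\cP_j}T(X),\qquad Q_j=\sum_{X\in\cP_j}1_{T(X)}P_X,\qquad Q_{j_0-1}=P_{X_B}.\]
The sets $S_j$ decrease. Let $S$ be their intersection.

The difference $Q_{j-1}-Q_j$ is a sum, over $X\in\cP_j$, of operators $1_{T'}P_X$ with $T'\subset\Z\setminus S(X)$. By \eqref{leak}, its norm is at most $CK^je^{-cN_j}$. Since $1_{\Z\setminus S_j}Q_j=0$,
\[\norm{1_{\Z\setminus S_j}P_{X_B}}\le\sum_{i\ge j_0}CK^ie^{-cN_i}\le\epsilon\]
if $j_0$ is large. Letting $j\to\infty$ gives the same bound for $S$.

It remains to count. Let $X\in\cP_j$. By Lemma \ref{SING} and \eqref{scales}, the part of $S(X)$ in an interval of length $N_{j+1}$ is covered by $K$ intervals of length $N_j$. Repeating this at the levels $j-1,\dots,j_0$ shows that $T(X)$ has at most $(N_{j_0}+1)K^{j-j_0+1}$ points in that interval. So $S_j$ has at most $CK^{2j}$ points there. For $N_j<R\le N_{j+1}$, \eqref{height} gives $j\le\log^*R+O(1)$, which proves the theorem.
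\end{proof}

\begin{proof}[Proof of Corollary \ref{RETURN}]
We use the standard relation between return probabilities and concentration; compare \cite{La,LP}. Let $\rho$ be $\rho_2$ or $\rho_*$.

If $\mu\ne0$ is $\rho$-thin, take a compact $X$ with $\mu(X)>0$ and $\cN(X,t)\le C/\rho(t)$. Partition it into $\cN(X,1/T)$ sets $X_i$ of diameter at most $1/T$. Inserting the Fej\'er weight $1-t/T$ into the time integral gives
\[\mathcal R_\mu(T)\ge c\sum_i\mu(X_i)^2\ge\frac{c\,\mu(X)^2}{\cN(X,1/T)}\ge c\rho(1/T).\]
If $\mu$ is uniformly $\rho$-H\"older, then
\[\mathcal R_\mu(T)\le\iint\min\Big(1,\frac2{T|E-E'|}\Big)d\mu(E)\,d\mu(E')\le C\rho(T^{-1/2})+CT^{-1/2}\le C\rho(1/T).\]
Now apply Theorems \ref{UPPER}, \ref{LOWER} and \ref{ANDERSON}.
\end{proof}

\end{document}
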